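\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{cor}[lemma]{Corollary}
\newtheorem{prop}[lemma]{Proposition}
\newtheorem{defn}[lemma]{Definition}
\newtheorem{conj}[lemma]{Conjecture}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\ft}{\mathfrak{t}}
\newcommand{\gl}{\mathfrak{gl}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Kh}{\operatorname{Kh}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Res}{\operatorname{Res}}
\newcommand{\Tr}{\operatorname{Tr}}
\DeclareMathOperator*{\hocolim}{hocolim}

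\title{An infinite family of differentials on Khovanov homology}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We deform Khovanov homology over the space of plane curves $x^2=a(z)$. This produces anticommuting differentials of bidegree $(2k+1,2k+4)$ for all $k\ge 0$, the first two of which have the degrees of the Lee and $E(-1)$ differentials. Every one of them is nonzero, and they exhibit Khovanov homology as the limit of an infinite tower of smaller link homologies. For odd $k$, the $k$th theory kills the infinite twist on more than $k$ strands, as the Jones--Wenzl projector is killed at level $k$.
\end{abstract}

\maketitle

\section{Introduction}

The Lee differential \cite{lee} and the $E(-1)$ differential \cite{ras,bal1} act on Khovanov homology with bidegrees $(h,q)=(1,4)$ and $(3,6)$. Each begins a spectral sequence whose limit has the same rank for all knots, and each gives a concordance invariant. In \cite{bal2}, Ballinger used a single complex containing both to define the homomorphisms $\Phi_K(\alpha)$. These behave much like the Upsilon invariant of knot Floer homology, where the two differentials come from two basepoints. It is less clear why Khovanov homology should have two, or whether it has more. We show that it has infinitely many, all coming from one deformation. The method is to make the construction of Cautis and Kamnitzer \cite{ck} linear over the affine Grassmannian. Throughout, $\Kh$ is unreduced Khovanov homology over $\C$.

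\begin{theorem}\label{main}
Let $R=\C[a_0,a_1,a_2,\dots]$, with $a_k$ in bidegree $(-2k,-2k-4)$. For each oriented link $L$ there is a complex of $R$-modules $C(L)=(\Kh(L)\otimes R,\partial)$, with $\partial$ of bidegree $(1,0)$, having the following properties:
\begin{itemize}
\item The isomorphism class of $C(L)$ is a link invariant.
\item $\partial=\sum_k a_kd_k+(\text{terms of higher order in the }a_k)$, so the $d_k$ are anticommuting differentials on $\Kh(L)$ of bidegree $(2k+1,2k+4)$.
\item For every $k$, there is a torus link on which $d_k\neq0$.
\end{itemize}
\end{theorem}

Evaluating the variables at the coefficients of a power series $a(z)=\sum a_kz^k$ and taking homology gives a $\Z/2$-graded invariant $\Kh(L;a)$. Put $\Kh_k(L)=\Kh(L;z^k)$. This is the limit of a spectral sequence starting at $\Kh(L)$ with first differential $d_k$. Recall that the trunk of $L$ is the least $2N$ such that some Morse position of $L$ meets each level plane in at most $2N$ points. It is at most twice the bridge number.

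\begin{theorem}\label{tower}
The dimension of $\Kh(L;a)$ depends only on $L$ and the order of vanishing of $a$. If $L$ has $|L|$ components, then
\[
2^{|L|}=\dim\Kh_0(L)=\dim\Kh_1(L)\le\dim\Kh_2(L)\le\dim\Kh_3(L)\le\cdots,
\]
and $\Kh_k(L)\cong\Kh(L)$ as soon as $2k$ is at least the trunk of $L$. Each of the inequalities is strict for some link.
\end{theorem}

So the first two spectral sequences have the degrees and limiting ranks of the Lee and $E(-1)$ spectral sequences. We do not prove that they are isomorphic to them; see Conjecture~\ref{compare}. The later ones have limits that depend on the knot.

The quantum grading on $\Kh_k$ is defined modulo $2k+4$, so its Euler characteristic is the Jones polynomial at a $(2k+4)$th root of unity. Collapsing the grading on $\Kh$ would also achieve this. What distinguishes level $k$ is that the Jones--Wenzl projector on $k+1$ strands becomes zero. The categorified projector is an infinite twist \cite{roz,cokr,cau}, and for odd $k$ it too becomes zero.

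\begin{theorem}\label{truncation}
Let $L_m$ be obtained from a link by inserting $m$ negative full twists on $n$ parallel strands. If $k$ is odd and $n>k$, then $\varinjlim_m\Kh_k(L_m)=0$, where the maps come from the skein triangle.
\end{theorem}

For torus links, the whole limiting complex can be calculated.

\begin{theorem}\label{stable}
With suitable grading shifts, the homotopy colimit over $m$ of the complexes $C(T_{n,-m})$ is quasi-isomorphic over $R$ to the Koszul complex
\[
R[u_0,\dots,u_{n-1}]\otimes\textstyle\bigwedge[\xi_0,\dots,\xi_{n-1}],\qquad
\partial\xi_k=\displaystyle\sum_{i+j=k}u_iu_j-a_k ,
\]
with $u_k$ in bidegree $(-2k,-2k-2)$ and $\xi_k$ in bidegree $(-2k-1,-2k-4)$.
\end{theorem}

At $a=0$ this is the complex predicted by Gorsky, Oblomkov, and Rasmussen \cite{gor}; see \cite{hog,bghw} for earlier work on that prediction. What we need from it is the dependence on $a$. This proves that the $d_k$ are nonzero. It also shows that the bound $n>k$ in Theorem~\ref{truncation} is sharp, since for $n\le k$ the class $1$ survives at $a=z^k$.

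The degree of $d_k$ is the specialization of the degree of the differential $d_{-k}$ that Dunfield, Gukov, and Rasmussen predicted on triply graded homology \cite{dgr}; see also \cite{cg}. To our knowledge, no such differential had been constructed on Khovanov homology for $k\ge2$. The deformations in \cite{bs,ck4} have one parameter for each component and are trivial for knots. Link homologies at prime roots of unity have been constructed in positive characteristic by Qi and Sussan \cite{qs}. Our tools are classical. We use Eisenbud's operators \cite{eis}, and the principle that matrix factorizations are supported on the critical locus, both in the spirit of \cite{pre}. The resulting localization is modelled on the theorems of Carrell and Lieberman \cite{cl} and Akyildiz and Carrell \cite{ac} on zeros of vector fields.

\section{A dg module from a link}

Let $O=\C[[z]]$. A lattice is a free $O$-submodule of rank two in $\C((z))^2$. Let $Y_m$ be the smooth projective variety of chains of lattices
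\[
O^2=L_0\subset L_1\subset\dots\subset L_m,\qquad \dim L_i/L_{i-1}=1,
\]
and let $\cE_i$ be the line bundle $L_i/L_{i-1}$. The group $\SL_2\times\C^\times$ acts on $Y_m$, where $z^j$ has $\C^\times$-weight $2j$. For $0<i<m$, let $X^i\subset Y_m$ be the divisor on which $L_{i+1}=z^{-1}L_{i-1}$. It is a $\PP^1$-bundle over $Y_{m-2}$ by
\[
p(L_\bullet)=(L_0,\dots,L_{i-1},zL_{i+2},\dots,zL_m),
\]
so it is a correspondence between $Y_{m-2}$ and $Y_m$. Let $Z^i\subset Y_m\times Y_m$ consist of the pairs of chains that agree except in position $i$.

Cautis and Kamnitzer assign a $\C^\times$-equivariant Fourier--Mukai kernel to each cup, cap, and crossing, and hence by convolution to each oriented tangle diagram. We use the following results of theirs \cite[\S\S1.2, 3.2, 4, 5]{ck}.

\begin{prop}\label{ckfacts}
\begin{enumerate}
\item Up to shifts, the kernels of the cup and cap at position $i$ are $\cG^i=\cE_i|_{X^i}$ and $\cF^i=\cE_{i+1}^\vee|_{X^i}$. Those of the two crossings are $\cO_{Z^i}$ and $\cT^i=(\cE_{i+1}^\vee\boxtimes\cE_i)|_{Z^i}$.
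\item Up to shifts of weight, $\cF^i*\cT^i\cong\cF^i[-1]$, and restriction to the two components of $Z^i$ gives exact sequences
\[
0\to\cO_\Delta\to\cT^i\to\cG^i*\cF^i\to0,\qquad
0\to\cG^i*\cF^i\to\cO_{Z^i}\to\cO_\Delta\to0 .
\]
\item Diagrams of isotopic tangles have isomorphic kernels.
\item The kernel of a link $L$ is a complex of graded vector spaces, whose cohomology in degree $i$ and weight $j$ is $\Kh^{i+j,j}(L)$.
\end{enumerate}
\end{prop}

All of these sheaves, and the sequences in (2), are also $\SL_2$-equivariant.

Fix $N$, and consider diagrams with $2r\le 2N$ strands at every level. Let $S=S_N$ be the variety of lattices $L$ with $z^NL_0\subset L\subset z^{-N}L_0$ and $\dim L/z^NL_0=2N$. Let $o=L_0\in S$, and define
\[
\pi\colon Y_{2r}\to S,\qquad \pi(L_\bullet)=z^rL_{2r}.
\]
The starting point of this paper is that the correspondences $X^i$ and $Z^i$ lie over $S$.

\begin{defn}
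A relative kernel from $Y=Y_{2r}$ to $Y'=Y_{2r'}$ is a complex with bounded coherent cohomology on the derived fiber product $Y\times_SY'$.
\end{defn}

Relative kernels are convolved by the usual formula, using triple fiber products over $S$. By base change \cite{bfn}, pushforward along $\iota\colon Y\times_SY'\to Y\times Y'$ respects convolution. So does pushforward along any other change of the base $S$. The functor $\iota_*$ is exact for the standard $t$-structures and detects zero objects. It is also fully faithful on the hearts, since the heart on a derived scheme consists of the sheaves on the underlying ordinary scheme. We record the consequence.

\begin{lemma}\label{lift}
If $\iota_*P$ and $\iota_*P'$ are sheaves placed in the same degree, every morphism between them lifts uniquely to a morphism $P\to P'$, and isomorphisms lift to isomorphisms. The same holds equivariantly.
\end{lemma}

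The sheaves in Proposition~\ref{ckfacts}(1) live on the ordinary fiber products, so they are relative kernels. Convolving them gives an $\SL_2\times\C^\times$-equivariant relative kernel $P(D)$ for each diagram $D$.

\begin{prop}\label{invariance}
If $D$ and $D'$ represent isotopic tangles and $N$ is large enough, then $P(D)\cong P(D')$ equivariantly.
\end{prop}
\begin{proof}
Suppose first that $D'$ is the identity, a cup, a cap, or a composite of two cups or caps in distant positions. Then $\iota_*P(D')$ is a shift of a line bundle on a connected smooth projective subvariety. By Proposition~\ref{ckfacts}(3) it is isomorphic to $\iota_*P(D)$. The space of maps between these two sheaves is one-dimensional, so $\SL_2$ acts trivially on it and the isomorphism is equivariant. Lemma~\ref{lift} lifts it.

This covers the second Reidemeister move, so crossings give invertible relative kernels. The remaining generating moves are the other Reidemeister moves, straightening a zigzag, sliding a strand across a cup or cap, and exchanging the heights of distant pieces. After composing both sides with inverses of crossings, each has the form already treated.
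\end{proof}

Since $Y_0$ is the point $o$, for a link diagram $P(D)$ is a dg module $M(L)$ over
\[
\cA=\C\otimes^{\mathbf L}_{\cO_{S,o}}\C ,
\]
and its cohomology is $\Kh(L)$. Increasing $N$ replaces $M(L)$ by its restriction along the map of algebras induced by $S_N\subset S_{N+1}$.

\begin{lemma}\label{trivialaction}
$\SL_2$ acts trivially on the cohomology of $M(L)$.
\end{lemma}
\begin{proof}
By semisimplicity and the sequences in Proposition~\ref{ckfacts}(2), it suffices to treat diagrams without crossings. By Proposition~\ref{invariance}, their cohomology is a tensor power of that of the unknot. The latter has dimension at most one in each bidegree.
\end{proof}

\section{Preliminaries on homological algebra}

Let $\Lambda$ be the exterior algebra on generators $\eps,\eps_0,\dots,\eps_{N-1}$ of cohomological degree $-1$. A dg $\Lambda$-module $M$ with bounded cohomology can be replaced by a bounded truncation, and we always do this. Let
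\[
\widehat M=\Big(M\otimes\C[b,c_0,\dots,c_{N-1}],\ d+b\eps+\sum c_k\eps_k\Big),
\]
where the new variables have degree $2$. If a torus acts on $\Lambda$ and $M$, we give $b$ and $c_k$ the weights opposite to those of $\eps$ and $\eps_k$.

\begin{lemma}\label{minimal}
If $H(M)$ is finite dimensional, then $\widehat M$ is equivariantly homotopy equivalent to a complex $H(M)\otimes\C[b,c_0,\dots,c_{N-1}]$ whose differential has no constant term. Up to equivariant isomorphism, this complex depends only on the quasi-isomorphism type of $M$.
\end{lemma}
\begin{proof}
Apply homological perturbation to an equivariant retraction of $M$ onto $H(M)$. The series terminate because $M$ is bounded. A quasi-isomorphism induces a map between the resulting complexes that is invertible modulo the variables, and hence invertible by the graded Nakayama lemma.
\end{proof}

We also need a periodic version. Let $Q$ be either $\C[\alpha_0,\dots,\alpha_{N-1}]$ or its quotient by a maximal ideal. Put $\eps_\alpha=\eps+\sum\alpha_k\eps_k$ and
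\[
\ft(M)=\big(M\otimes Q[b^{\pm1}],\ d+b\eps_\alpha\big).
\]
This comes from $\widehat M$ by setting $c_k=b\alpha_k$ and inverting $b$. The same formula applies to a bounded complex of quasi-coherent $\cO_U\otimes\Lambda$-modules on a smooth variety $U$, and gives a complex on $U\times\Spec Q$.

Before $b$ is inverted, this complex agrees in any bounded range of degrees with its reduction modulo a high power of $b$, which is a finite extension of shifts of $M\otimes Q$. It follows that $\ft$ preserves quasi-isomorphisms and exact triangles. It also commutes with derived global sections, and with derived pullback to subvarieties and field-valued points, since these functors have finite cohomological amplitude and preserve direct sums.

\begin{lemma}\label{neeman}
Let $j\colon V\to X$ be an open subset of a variety, possibly empty, and let $\cN$ be a possibly unbounded quasi-coherent complex on $X$. If the derived fiber of $\cN$ vanishes at every geometric point outside $V$, then $\mathbf R\Gamma(X,\cN)\to\mathbf R\Gamma(V,\cN)$ is a quasi-isomorphism.
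\end{lemma}
\begin{proof}
By base change, all derived fibers of the cone of $\cN\to\mathbf Rj_*j^*\cN$ vanish. On a noetherian scheme, such a complex is zero \cite[\S2]{nee}.
\end{proof}

Here and below, geometric points are taken over all algebraically closed fields $K\supset\C$.

\section{Invariants of dg modules}

The group $H^{-1}(\cA)$ is the Zariski cotangent space $T_o^*S$. A first order deformation of the lattice $L_0$ is an $O$-linear map $L_0\to\C((z))^2/L_0$, so
\[
T_oS\subset z^{-N}\gl_2(O)/\gl_2(O).
\]
Each $\varphi\in\gl_2(O)$ therefore gives a class $[\varphi]\in H^{-1}(\cA)$, namely the covector $\eta\mapsto\Res\Tr(\varphi\eta)\,dz$. This class is zero if $z^N$ divides $\varphi$.

Let $e,f$ be the standard upper and lower triangular nilpotent matrices, and let $T\subset\SL_2$ be the diagonal torus. As $\Lambda$ is a free graded commutative algebra, a map $\Lambda\to\cA$ is determined up to homotopy by the cohomology classes of the images of the generators. Take the $T\times\C^\times$-equivariant map with
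\[
\eps\mapsto[e],\qquad \eps_k\mapsto[z^kf],
\]
and apply Lemma~\ref{minimal} to $M(L)$. Every $c_k$ has $T$-weight opposite to that of $b$, and $T$ acts trivially on $\Kh(L)$ by Lemma~\ref{trivialaction}. So the entries of the resulting differential are polynomials in
\[
a_k=bc_k .
\]
The same is true of the entries of any equivariant isomorphism between two such complexes.

\begin{defn}
$C(L)$ is $\Kh(L)\otimes R$ with this differential.
\end{defn}

The classes $[e]$ and $[z^kf]$ have $\C^\times$-weights $2$ and $2k+2$. Hence $a_k$ has degree $4$ and weight $-2k-4$, which by Proposition~\ref{ckfacts}(4) is the Khovanov bidegree $(-2k,-2k-4)$. Increasing $N$ only adds generators $\eps_k$ that may be taken to act by zero, so it does not change $C(L)$. Together with Proposition~\ref{invariance}, this proves the first two parts of Theorem~\ref{main}.

The class of $\eps_\alpha$ is that of the matrix
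\[
\varphi_\alpha=\begin{pmatrix}0&1\\ \alpha(z)&0\end{pmatrix},\qquad \alpha(z)=\sum\alpha_kz^k,
\]
whose characteristic polynomial is $x^2-\alpha(z)$. If $Q$ is the polynomial ring, the $T$-invariant part of $\ft(M(L))$ is homotopy equivalent to $C(L)$, taken over $\C[a_0,\dots,a_{N-1}]$ with $a_k=b^2\alpha_k$. If $Q=\C$ is given by the coefficients of a series $a$, then $\ft(M(L))$ is a $2$-periodic complex computing $\Kh(L;a)$.

\subsection{Basic properties of $\Kh_k$}

\begin{prop}\label{trunk}
If $L$ has trunk at most $2k$, then $\Kh_k(L)\cong\Kh(L)$.
\end{prop}
\begin{proof}
We may take $N=k$, and then $\partial$ does not involve $a_k$.
\end{proof}

\begin{prop}\label{order}
If $a$ vanishes to order exactly $k$, then $\Kh(L;a)\cong\Kh_k(L)$. Moreover, $\dim\Kh_k(L)\le\dim\Kh_{k+1}(L)$.
\end{prop}
\begin{proof}
Any $\gamma\in\operatorname{GL}_2(O)\rtimes\operatorname{Aut}(O)$ acts on lattices, and hence compatibly on $S$ and all the $Y_{2r}$. It fixes $o$ and preserves each sheaf in Proposition~\ref{ckfacts}(1). Forgetting the equivariant structures, $M(L)$ is therefore isomorphic to its twist by the automorphism $\gamma$ of $\cA$. So two classes in $H^{-1}(\cA)$ related by $\gamma$ give the same periodic homology.

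By invariance of the residue, $\gamma$ acts on the classes $[\varphi]$ as it acts on the matrix-valued forms $\varphi\,dz$. Integrating $\sqrt a\,dz$ gives a formal coordinate $w$ with $a\,dz^2=w^kdw^2$. Conjugation by $\operatorname{diag}(1,dz/dw)$ then takes $(e+af)\,dz$ to $(e+w^kf)\,dw$. This proves the first statement. For the second, apply upper semicontinuity to the family $a=z^{k+1}+tz^k$ at $t=0$.
\end{proof}

\section{Localization and crossing changes}

Cutting a link diagram at a level with $2r$ strands writes $M(L)=A*B$. Here $B$ is a relative kernel from $Y_0$ to $Y=Y_{2r}$, and $A$ is one from $Y$ to $Y_0$. Both are supported on $F=\pi^{-1}(o)$. We will see that only the chains of $\varphi_\alpha$-stable lattices in $F$ contribute to $\ft(A*B)$. In this section $A$ and $B$ may be any relative kernels of these types.

Choose an affine neighborhood $S^\circ$ of $o$, and functions $W,W_0,\dots,W_{N-1}$ on it that vanish at $o$ and have differentials $[e],[f],\dots,[z^{N-1}f]$ there. We can do this $T\times\C^\times$-equivariantly. The map $S^\circ\to\C^{N+1}$ given by these functions induces our map $\Lambda\to\cA$. Put $U=\pi^{-1}(S^\circ)$, and use the same letters for the functions pulled back to $U$.

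After changing the base to $\C^{N+1}$, both $A$ and $B$ are dg modules over the Koszul algebra $\cO_U\otimes\Lambda$, with $d\eps=W$ and $d\eps_k=W_k$. The convolution formula reads
\begin{equation}\label{pairing}
A*B=\mathbf R\Gamma\big(U,A\otimes^{\mathbf L}_{\cO_U}B\big),
\end{equation}
where each generator of $\Lambda$ acts by its action on $B$ minus its action on $A$.

Let $x=(y,\alpha)$ be a geometric point of $F\times\Spec Q$, defined over $K$. All the functions vanish at $y$, so the derived fiber $B_y$ is a dg module over $K\otimes\Lambda$ with finite dimensional cohomology. Write
\[
\ft_x(B)=\big(B_y[b^{\pm1}],\ d+b\eps_\alpha\big).
\]

\begin{lemma}\label{critical}
If some lattice $L_i$ in the chain $y$ is not preserved by $\varphi_\alpha$, then $\ft_x(B)$ is acyclic.
\end{lemma}
\begin{proof}
Work over $K$, and let $W_\alpha=W+\sum\alpha_kW_k$. Given $\eta\in\End(L_i)\subset\gl_2(K((z)))$, apply $1+\delta\eta$ to $L_i,\dots,L_{2r}$, where $\delta^2=0$, and leave the earlier lattices alone. Since $L_i$ is fixed, this is a tangent vector to $Y$ at $y$. Its image in $T_oS$ is the class of $\eta$, so the derivative of $W_\alpha$ along it is $\Res\Tr(\varphi_\alpha\eta)\,dz$. Under this pairing $\End(L_i)$ is its own annihilator, and $\varphi_\alpha\notin\End(L_i)$. Hence $dW_\alpha\neq0$ at $y$.

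Choose local coordinates $w_1=W_\alpha,w_2,\dots,w_{2r}$ at $y$. Then $B_y$ is computed by tensoring $B$ with the Koszul resolution of $K$, which has odd generators $\theta_j$ with $d\theta_j=w_j$. In this model the degree $-1$ operator is $\eps_\alpha-\theta_1$. The operator $\partial/\partial\theta_1$ anticommutes with $d$, and its anticommutator with $\eps_\alpha-\theta_1$ is $-1$. It is therefore a nullhomotopy of the invertible map $-b$.
\end{proof}

\begin{lemma}\label{localize}
Let $B_0\to B_1\to\cdots$ be relative kernels from $Y_0$ to $Y$, and let $V\subset U$ be open. Suppose that $\varinjlim H(\ft_x(B_m))=0$ for every $x=(y,\alpha)$ with $y$ in the support of $A$ but not in $V$. Then restriction is a quasi-isomorphism
\[
\hocolim_m\ft(A*B_m)\simeq\hocolim_m\mathbf R\Gamma\big(V\times\Spec Q,\ \ft(A\otimes^{\mathbf L}B_m)\big).
\]
\end{lemma}
\begin{proof}
By \eqref{pairing}, the left side is the derived global sections of $\cN=\hocolim\ft(A\otimes^{\mathbf L}B_m)$. The fiber of $\cN$ at $x$ is zero if $y$ is outside the support of $A$. Otherwise it is the homotopy colimit of the periodic complexes of the modules $A_y\otimes_K(B_m)_y$. The module $A_y$ is a finite extension of shifts of the trivial module $K$, so this fiber vanishes whenever $\varinjlim H(\ft_x(B_m))=0$. Now apply Lemma~\ref{neeman}.
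\end{proof}

\begin{prop}\label{smooth}
For $k=0$ and $k=1$, $\dim\Kh_k(L)=2^{|L|}$.
\end{prop}
\begin{proof}
Take $Q=\C$ and $\varphi=e+z^kf$. For $k=0$, a $\varphi$-stable lattice is a sum of lattices in the two eigenspaces of $\varphi$. For $k=1$, the ring $O[\varphi]=\C[[\varphi]]$ is a discrete valuation ring, and the stable lattices are the $\varphi^jL_0$. In both cases the set $\Sigma\subset F$ of stable chains is finite.

Let $E\subset Y$ be an effective divisor missing $\Sigma$, and let $B'$ be the cone of $B(-E)\to B$. Its fibers vanish off $E$, and $\ft_x(B')$ is acyclic at points of $E\cap F$ by Lemma~\ref{critical}. Lemma~\ref{localize}, with a constant sequence and $V$ empty, gives $\ft(A*B(-E))\simeq\ft(A*B)$. Every line bundle on $Y$ comes from a difference of two such divisors. So tensoring with a line bundle at any level of a diagram does not change the periodic homology.

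By Proposition~\ref{ckfacts}(1), the two crossings differ by a shift and by line bundles at the two adjacent levels. Thus $\dim\Kh_k$ is unchanged by crossing changes, and we may assume that $L$ is an unlink. Then $\Kh(L)$ lies in homological degree zero, and $\partial=0$ by parity.
\end{proof}

For example, the right-handed trefoil has generators $v_{h,q}$ in bidegrees $(0,1)$, $(0,3)$, $(2,5)$, and $(3,9)$. The gradings and Proposition~\ref{smooth} force $\partial v_{2,5}=a_0v_{3,9}$ and $\partial v_{0,3}=a_1v_{3,9}$, up to nonzero scalars.

\section{Twisting calculations and a conjecture on Floer homology}

Keep the notation of the previous section, and let $2\le n\le2r$. Let $i_0,i_1,\dots$ run cyclically through $1,\dots,n-1$, and define
\[
B_0=B,\qquad B_{m+1}=\cT^{i_m}*B_m .
\]
This twists the first $n$ strands, one crossing at a time. By Lemma~\ref{lift}, the skein maps $\cO_\Delta\to\cT^i$ are maps of relative kernels, so they give maps $B_m\to B_{m+1}$. The oriented resolution maps into the crossing, so for strands oriented in parallel these are negative crossings. Orientations only affect grading shifts, which we suppress.

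\begin{lemma}\label{backtrack}
If $y\in F\cap X^i$ for some $i<n$, then $\varinjlim H(\ft_x(B_m))=0$ for every $x=(y,\alpha)$.
\end{lemma}
\begin{proof}
Let $\ell\cong\PP^1_K$ be the fiber of $p\colon X^i\to Y_{2r-2}$ through $y$. It is obtained by varying $L_i$, and it lies in $F$. We first show that the colimit is the same at all $K$-points of $\ell$.

The map of relative kernels $\cF^i\to\cF^i*\cT^i$ is zero, because by Proposition~\ref{ckfacts}(2) its source has cohomology only in degree $0$ and its target only in degree $1$. So $\cF^i*B_m\to\cF^i*B_{m+1}$ is zero whenever $i_m=i$, which happens infinitely often. By base change, the fiber of $\cF^i*B_m$ at $p(y)$ is the $\Lambda$-module $\mathbf R\Gamma(\ell,B_m|_\ell\otimes\cO(-1))$. Thus the complex $\cN=\hocolim\ft(B_m|_\ell)$ on $\ell$, formed at the given $\alpha$, satisfies $\mathbf R\Gamma(\cN(-1))=0$. The resolution of the diagonal of $\PP^1$ gives an exact triangle
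\[
\mathbf R\Gamma(\cN(-1))\otimes\cO(-1)\to\mathbf R\Gamma(\cN)\otimes\cO\to\cN ,
\]
so all fibers of $\cN$ are isomorphic, as claimed.

We are therefore free to replace $L_i$ by any lattice strictly between $L_{i-1}$ and $z^{-1}L_{i-1}$. If $i>1$, choose $z^{-1}L_{i-2}$, which moves $y$ into $X^{i-1}$. Repeating this, we reach $i=1$. Since $\varphi_\alpha(0)$ is not a scalar, we can then choose $L_1$ not to be preserved by $\varphi_\alpha$, and Lemma~\ref{critical} applies.
\end{proof}

If $y$ lies in none of $X^1,\dots,X^{n-1}$, then $L_0,\dots,L_n$ is a path without backtracking in the tree of lattices up to scaling. It is a geodesic, so $L_n/L_0\cong K[z]/z^n$ \cite[Chapter II]{ser}.

\begin{proof}[Proof of Theorem~\ref{truncation}]
After an isotopy outside the twisting region, the twisted strands are the first $n$ at their level. Take $Q=\C$ and $\varphi=e+z^kf$. By Lemma~\ref{localize} with $V$ empty, it suffices to show that the colimit vanishes at every point $y$ of $F$. Lemmas~\ref{critical} and~\ref{backtrack} leave only the case in which $L_n/L_0\cong K[z]/z^n$ and $\varphi$ preserves $L_n$. Then $\varphi$ acts on this quotient by an element $u$ with $u^2\equiv z^k\pmod{z^n}$. This is impossible when $k$ is odd and less than $n$.
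\end{proof}

\begin{proof}[Proof of Theorem~\ref{stable}]
Take $N=r=n$ and $Q=\C[\alpha_0,\dots,\alpha_{n-1}]$. Let $B$ consist of $n$ nested cups and $A$ of $n$ nested caps, so that the links $T_{n,-m}$ form a cofinal subsequence. (For $n=1$ the sequence is constant.) Both kernels are shifts of line bundles on
\[
G=\{L_\bullet: L_{n+j}=z^{-j}L_{n-j}\text{ for }0\le j\le n\}\cong Y_n .
\]

For polynomials $u=\sum_{j<n}u_jz^j$ and $v=\sum_{j<n}v_jz^j$, put
\[
g=\begin{pmatrix}z^{-n}&0\\ z^{-n}u&1\end{pmatrix},\qquad
L_n=gL_0,\qquad L_{2n}=g(1+ve)g^{-1}\,z^{-n}L_0 .
\]
The modules $L_n/L_0$ and $L_{2n}/L_n$ are cyclic of length $n$, so these lattices determine the whole chain. The $u_j,v_j$ are coordinates on an open subset $\C^{2n}\subset Y_{2n}$. Let $V$ be its intersection with $U$. This is affine and $T\times\C^\times$-stable, it misses $X^i$ for $i<n$, and $G\cap V=\{v=0\}=\Spec\C[u_0,\dots,u_{n-1}]$.

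A point of $G$ outside $V$ either lies in some $X^i$ with $i<n$, or has $L_1/L_0$ spanned by $(0,z^{-1})$. In the second case $L_1$ is preserved by no $\varphi_\alpha$. So Lemmas~\ref{critical} and~\ref{backtrack} allow us to apply Lemma~\ref{localize}. The cone of $B_m\to B_{m+1}$ is supported on $X^{i_m}$, so all these maps are isomorphisms over $V$. Therefore
\[
\hocolim_m\ft(A*B_m)\simeq\mathbf R\Gamma\big(V\times\Spec Q,\ \ft(A\otimes^{\mathbf L}B)\big).
\]

On $V$, resolve $B$ by the Koszul complex with odd generators $\theta_j$ and $d\theta_j=v_j$. Write $W=\sum g_jv_j$ and let $\eps$ act as $\sum g_j\theta_j$, and do likewise for each $W_k$ and $\eps_k$. The generators of $\Lambda$ act by zero on the sheaf $A$. Hence, up to a shift, $A\otimes^{\mathbf L}B$ is $\C[u_j]\otimes\bigwedge[\theta_j]$ with zero differential, and $\eps_\alpha$ acts by
\[
\sum_j\frac{\partial W_\alpha}{\partial v_j}\Big|_{v=0}\,\theta_j .
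\]
Now $geg^{-1}=z^{-n}\binom{1}{u}(-u,\ 1)$, so the part of $W_\alpha$ linear in $v$ is
\[
\Res\Tr\big(\varphi_\alpha\,v\,geg^{-1}\big)\,dz=\Res\, z^{-n}v\,(\alpha-u^2)\,dz .
\]
Thus the coefficient of $\theta_j$ is the coefficient of $z^{n-1-j}$ in $\alpha-u^2$. Identify $\bigwedge[\theta_j]$ with $\bigwedge[\xi_k]$ so that $\theta_j$ acts as $-\partial/\partial\xi_{n-1-j}$. The complex becomes the Koszul complex of the first $n$ coefficients of $b(u^2-\alpha)$.

All of this is $T\times\C^\times$-equivariant. The $T$-invariant part is generated by the elements $bu_k$, $b\xi_k$, and $a_k=b^2\alpha_k$, and is the complex in the statement. The element $bu_k$ has degree $2$ and weight $-2k-2$, which is the stated bidegree. The bidegree of the odd generators is then determined by the differential.
\end{proof}

\begin{cor}\label{nonzero}
If $n>k\ge1$, then $d_k\neq0$ on $\Kh(T_{n,-m})$ for all large $m$.
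\end{cor}
\begin{proof}
The map $d_k$ is the Bockstein homomorphism for the coefficient ring $\C[a_k]/a_k^2$. It therefore commutes with colimits and can be computed in the complex of Theorem~\ref{stable}. Consider the element
\[
\mu_k=\sum_{i+j=k}(2i-j)u_i\xi_j
\]
from \cite{gor}. The identity $2u'u^2=u(u^2)'$ gives
\[
\partial\mu_k=-\sum_{i+j=k}(2i-j)u_ia_j .
\]
So $\mu_k$ is a cycle at $a=0$, and $d_k[\mu_k]=k[u_0]$. This class is nonzero, since boundaries at $a=0$ are at least quadratic in the $u_i$.
\end{proof}

\begin{proof}[Proof of Theorems~\ref{main} and~\ref{tower}]
The last part of Theorem~\ref{main} follows from Corollary~\ref{nonzero} for $k\ge1$, and from the trefoil for $k=0$. Propositions~\ref{trunk}, \ref{order}, and~\ref{smooth} give all of Theorem~\ref{tower} except strictness. For $k\ge1$ and large $m$, the link $L=T_{k+1,-m}$ has $d_k\ne0$ and trunk at most $2k+2$. The terms of $\partial$ at $a=z^k$ have distinct bidegrees and cannot cancel, so
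\[
\dim\Kh_k(L)<\dim\Kh(L)=\dim\Kh_{k+1}(L).\qedhere
\]
\end{proof}

The curves $x^2=1$ and $x^2=z$ are smooth, and they give the two theories of constant rank. The first singular curve is the node $x^2=z^2$. Its variable $a_2$ is the only one of degree zero for $\delta=q-2h$, so $\Kh_2$ is $\delta$-graded, as is the target of Dowlin's spectral sequence to knot Floer homology \cite{dow}. It also retains the grading by $q-h$ modulo $4$, which survives in the spectral sequence to singular instanton homology \cite{km}. This suggests the following.

\begin{conj}\label{compare}
For a knot $K$, setting $a_1=1$ and $a_k=0$ for $k\ge2$ in $C(K)$ gives the complexification of Ballinger's filtered complex \cite{bal1}, up to homotopy equivalence and with $a_0=x^2$. Furthermore, $\Kh_2(K)\cong I^\sharp(K;\C)$, up to mirroring.
\end{conj}

If this holds, the complex defining $\Phi$ and a Floer homology of $K$ are two specializations of the single complex $C(K)$. That would be a first step toward explaining the similarity between $\Phi$ and $\Upsilon$ observed in \cite{bal2}.

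\begin{thebibliography}{99}

\bibitem{ac} E.~Akyildiz and J.~B.~Carrell, \emph{Cohomology of projective varieties with regular $SL_2$ actions}, Manuscripta Math. \textbf{58} (1987).

\bibitem{bal1} W.~Ballinger, \emph{Concordance invariants from the $E(-1)$ spectral sequence on Khovanov homology}, preprint (2020).

\bibitem{bal2} W.~Ballinger, \emph{A family of concordance homomorphisms from Khovanov homology}, arXiv:2012.06030.

\bibitem{bghw} W.~Ballinger, E.~Gorsky, M.~Hogancamp, and J.~Wang, \emph{Stable deformed $\mathfrak{gl}_N$ homology of torus knots}, preprint (2025).

\bibitem{bs} J.~Batson and C.~Seed, \emph{A link-splitting spectral sequence in Khovanov homology}, Duke Math. J. \textbf{164} (2015).

\bibitem{bfn} D.~Ben-Zvi, J.~Francis, and D.~Nadler, \emph{Integral transforms and Drinfeld centers in derived algebraic geometry}, J. Amer. Math. Soc. \textbf{23} (2010).

\bibitem{cl} J.~B.~Carrell and D.~I.~Lieberman, \emph{Holomorphic vector fields and Kaehler manifolds}, Invent. Math. \textbf{21} (1973).

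\bibitem{cau} S.~Cautis, \emph{Clasp technology to knot homology via the affine Grassmannian}, Math. Ann. \textbf{363} (2015).

\bibitem{ck} S.~Cautis and J.~Kamnitzer, \emph{Knot homology via derived categories of coherent sheaves, I: the $\mathfrak{sl}(2)$-case}, Duke Math. J. \textbf{142} (2008), 511--588.

\bibitem{ck4} S.~Cautis and J.~Kamnitzer, \emph{Knot homology via derived categories of coherent sheaves IV, coloured links}, Quantum Topol. \textbf{8} (2017), 381--411.

\bibitem{cg} A.~Chandler and E.~Gorsky, \emph{Structures in HOMFLY-PT homology}, Exp. Math. (2024).

\bibitem{cokr} B.~Cooper and V.~Krushkal, \emph{Categorification of the Jones--Wenzl projectors}, Quantum Topol. \textbf{3} (2012).

\bibitem{dow} N.~Dowlin, \emph{A spectral sequence from Khovanov homology to knot Floer homology}, arXiv:1811.07848.

\bibitem{dgr} N.~Dunfield, S.~Gukov, and J.~Rasmussen, \emph{The superpolynomial for knot homologies}, Experiment. Math. \textbf{15} (2006).

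\bibitem{eis} D.~Eisenbud, \emph{Homological algebra on a complete intersection, with an application to group representations}, Trans. Amer. Math. Soc. \textbf{260} (1980).

\bibitem{gor} E.~Gorsky, A.~Oblomkov, and J.~Rasmussen, \emph{On stable Khovanov homology of torus knots}, Exp. Math. \textbf{22} (2013).

\bibitem{hog} M.~Hogancamp, \emph{A polynomial action on colored $\mathfrak{sl}_2$ link homology}, arXiv:1405.2574.

\bibitem{km} P.~Kronheimer and T.~Mrowka, \emph{Khovanov homology is an unknot-detector}, Publ. Math. IH\'ES \textbf{113} (2011).

\bibitem{lee} E.~S.~Lee, \emph{An endomorphism of the Khovanov invariant}, Adv. Math. \textbf{197} (2005).

\bibitem{nee} A.~Neeman, \emph{The chromatic tower for $D(R)$}, Topology \textbf{31} (1992).

\bibitem{pre} A.~Preygel, \emph{Thom--Sebastiani and duality for matrix factorizations}, preprint (2011).

\bibitem{qs} Y.~Qi and J.~Sussan, \emph{On some $p$-differential graded link homologies}, Forum Math. Pi \textbf{10} (2022).

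\bibitem{ras} J.~Rasmussen, \emph{Some differentials on Khovanov--Rozansky homology}, Geom. Topol. \textbf{19} (2015).

\bibitem{roz} L.~Rozansky, \emph{An infinite torus braid yields a categorified Jones--Wenzl projector}, Fund. Math. \textbf{225} (2014).

\bibitem{ser} J.-P.~Serre, \emph{Trees}, Springer, 1980.

\end{thebibliography}

\end{document}
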